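\documentclass[12pt]{amsart}
\usepackage{amssymb}

\def\R{{\mathbb R}}
\def\EE{{\mathbb E}}
\def\PP{{\mathbb P}}
\def\BB{{\mathcal B}}

\swapnumbers
\theoremstyle{plain}
\newtheorem{Theorem}{\bf Theorem}[section]
\newtheorem{Lemma}[Theorem]{\bf Lemma}
\newtheorem{Corollary}[Theorem]{\bf Corollary}
\newtheorem{Proposition}[Theorem]{\bf Proposition}
\theoremstyle{definition}
\newtheorem{Definition}[Theorem]{\bf Definition}
\theoremstyle{remark}
\newtheorem{Remark}[Theorem]{\bf Remark}
\renewcommand{\proofname}{{\bf Proof:}}

\title[Polyhedra with two variables per inequality]
{Polyhedra with two variables per inequality and the polynomial Hirsch conjecture}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract} We study the graph of polyhedra defined by linear inequalities in at most two variables each, with arbitrary real coefficients. We prove the polynomial Hirsch conjecture for this class: with $m$ inequalities in $d$ variables, the diameter is $O(m^3d^C)$ for an absolute constant $C$. We first treat monotone systems, where a random contraction procedure yields short edge paths which never go below their initial vertex. We then exploit this one--sided control to remove all conditions on signs and boundedness.
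\end{abstract}

\maketitle

\section{Introduction}

We deal with polyhedra in $\R^d$ defined by $m$ linear inequalities, each involving at most two variables. We show that any two vertices are joined by a path of $O(m^3d^C)$ edges, where $C$ is an absolute constant, see Theorem \ref{main}. Nothing is assumed on the size or the signs of the coefficients, nor on the pairs of variables which occur. The polyhedron may be degenerate or unbounded.

The polynomial Hirsch conjecture asserts that the diameter of the graph of every pointed polyhedron is bounded by a polynomial in $m$ and $d$. The original bound $m-d$ fails even for polytopes \cite{Santos}. The general upper bounds are that of Larman \cite{Larman}, which is exponential in $d$, and the bound $m^{O(\log d)}$ of Kalai and Kleitman \cite{KK}, whose refinements, see \cite{Todd}, \cite{LGY}, are still superpolynomial. Polynomial bounds hold when the subdeterminants of an integer constraint matrix are polynomially bounded \cite{DF}, \cite{BDEHN}.

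Systems with two variables per inequality escape these last results. They include the duals of generalized flow problems and of deterministic Markov decision processes, as well as the Klee--Minty cubes. Strongly polynomial algorithms are available for feasibility \cite{Megiddo} and optimization \cite{DKNOV}, but they do not move along edges. Polynomial diameter is known for difference constraints $x_i-x_j\le c$, by Balinski \cite{Balinski} and Borgwardt, Finhold and Hemmecke \cite{BFH}. For the whole class, the closest result is the polynomial bound of Dadush, Kober and Koh \cite{DKK} on the circuit diameter, a relaxation in which walks may cross the interior; Natura \cite{Natura} has obtained such a bound for all polyhedra. As far as we know, no polynomial bound on the length of edge paths was available for the class.

We look for a short sequence of points such that any two consecutive ones lie in a face of small dimension. We begin with monotone systems, whose solution sets are lattices. We follow the segment from a vertex to the greatest solution, keeping about $\sqrt d$ variables on it and letting the others run ahead. This is done by a random contraction, see Proposition \ref{cover}, and reduces the dimension from $d$ to $d^{2/3}$ at a polynomial cost. Giving the other variables their largest values at all times would not do, since this is a parametric shortest path problem, which can have $d^{\Omega(\log d)}$ breakpoints \cite{Carstensen}.

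The outcome, see Theorem \ref{mono}, is a short edge path which stays above its initial vertex. This property is the key to the general case. When one variable is increased, those which are forced to move form a monotone system, up to a change of signs. Theorem \ref{mono} moves them along edges inside a box, where the nonmonotone inequalities cannot be violated. The remaining variables are kept on tight inequalities by the procedure of Proposition \ref{sweep}.

Some tools are classical. Composing inequalities along paths goes back to Nelson \cite{Nelson} and Shostak \cite{Shostak}, and the doubling estimate in Appendix \ref{approots} to \cite{Nelson} and Gusfield \cite{Gusfield}. Keeping few inequalities per pair of variables between breakpoints is an idea of Hochbaum and Naor \cite{HN}. Our contraction is of random mate type, as in \cite{MR}, and we analyze it by sampling lower envelopes, following Clarkson and Shor \cite{CS}.

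We proceed in the following order. Section \ref{setting} contains the definitions. In Section \ref{local} we analyze systems whose bounds are gradually relaxed, and in Section \ref{segments} we describe the contraction. Section \ref{monotone} deals with monotone systems, and the main result is deduced in Section \ref{general}.

Appendix \ref{basic} proves the elementary facts stated in Section \ref{setting}, and Appendix \ref{approots} a sampling lemma used in Section \ref{monotone}.

\bigskip

\section{Setting of the problem}\label{setting}

A {\it $(d,m)$--system} consists of at most $m$ weak linear inequalities in at most $d$ real variables, each with at most two nonzero coefficients. It is {\it monotone} if every inequality in two variables can be written as
\begin{equation}\label{arc}
x_i\le\varphi(x_j),\qquad\hbox{$\varphi$ affine and strictly increasing.}
\end{equation}
We apply the same terms to the solution set. Vectors are compared componentwise, $x\vee y$ is the componentwise maximum, and $x_K$ is the restriction of $x$ to a set $K$ of variables. The greatest and the least element of a set, when they exist, are its {\it top} and {\it bottom}. All constants in the $O$ notation are absolute.

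A {\it flat} is a nonempty affine space obtained by turning some of the inequalities into equations and discarding the others. The affine hull of a nonempty face is a flat. The dimension of the smallest face containing $x$ is denoted by $\dim x$.

\begin{Definition} A {\it $k$--chain} of length $N$ in a polyhedron $P$ is a sequence $y^0,\dots,y^N$ of points of $P$ such that any two consecutive ones lie in a face of dimension at most $k$.
\end{Definition}

\begin{Lemma}\label{elementary} Let $P$ be a nonempty $(d,m)$--system.
\begin{itemize}
\item[{\bf i)}] The variables which are not constant on a flat $L$ split into $\dim L$ classes, called {\em clusters}. Any choice of one variable per cluster gives coordinates on $L$, and each variable of a cluster is a nonconstant affine function of the chosen one, increasing if $P$ is monotone. Hence a face of dimension $k$ is a $(k,m)$--system in these coordinates. If $P$ is monotone, so is the face, and the order is preserved.
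\item[{\bf ii)}] If $P$ is monotone, it is closed under componentwise maximum and minimum. If in addition it is bounded above (resp. below), it has a top (resp. bottom), which is a vertex.
\item[{\bf iii)}] If $P$ is monotone and bounded above, any vertex $p$ other than the top has a neighbor $p'\ge p$.
\item[{\bf iv)}] A $k$--chain in the intersection of $P$ with $s$ hyperplanes or slabs is a $(k+s)$--chain in $P$.
\end{itemize}
\end{Lemma}

See Appendix \ref{basic} for the proof, and \cite{FK} for more on the lattice structure. The only diameter estimate we borrow is Larman's, in the form given in \cite{EHRR}. We use it for $k\le4$.

\begin{Theorem}\label{larman} A pointed polyhedron of dimension $k$ with at most $m$ facets has diameter at most $2^{k-1}m$.
\end{Theorem}

\bigskip

\section{Local analysis of systems with moving bounds}\label{local}

We consider a {\it fixed} system in at most $d$ variables, with at most two variables per inequality, together with finitely many {\it moving bounds}
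\[\pm x_v\le g(t),\qquad t\in[t_0,t_1],\]
where each $g$ is continuous and nondecreasing. We denote by $G_t$ the solution set at time $t$.

\begin{Definition} A {\it configuration} consists of a flat $L$ of the fixed system and, for each cluster $X$ of $L$, a coordinate $\xi_X=\pm x_v$ with $v\in X$ and a number $\beta_X$. Let $h_X(t)$ be the least upper bound imposed on $\xi_X$ by the moving bounds. The {\it box} of the configuration is
\[\BB(t)=\{x\in L\mid \beta_X\le\xi_X\le h_X(t)\ \hbox{for all $X$}\},\]
and its {\it corner} $c(t)$ is the point with $\xi_X=h_X(t)$ for all $X$. The configuration is {\it admissible} at $t$ if $\beta_X\le h_X(t)<+\infty$ for all $X$ and $\BB(t)\subset G_t$.
\end{Definition}

The corner of an admissible configuration is a vertex of $G_t$.

\begin{Proposition}\label{sweep} Let $x$ be a vertex of $G_{t_0}$. There are times $t_0=s_0\le\dots\le s_N=t_1$, with $N\le d+1$, and configurations with boxes $\BB_n$ and corners $c_n$, $n=1,\dots,N$, such that
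\begin{itemize}
\item[{\bf i)}] the $n$--th one is admissible in $[s_{n-1},s_n]$, and $c_1(t_0)=x$;
\item[{\bf ii)}] $c_n(s_n)$ is joined to $c_{n+1}(s_n)$ by a $2$--chain in $G_{s_n}$, and these chains have total length at most $2d$.
\end{itemize}
If the fixed system is monotone, all moving bounds are upper bounds and the $G_t$ are bounded above, then all boxes and chains can be taken above $x$.
\end{Proposition}

\begin{proof} We start from the flat defined by the fixed inequalities tight at $x$. Since $x$ is a vertex, each cluster $X$ carries a tight moving bound. We orient $\xi_X$ so that this is an upper bound and set $\beta_X=h_X(t_0)$. The box at $t_0$ is $\{x\}$.

We keep a configuration until the last time $s$ at which it is admissible. The box grows continuously, and the moving bounds keep holding on it, because they are relaxed in time. Hence, if $s<t_1$, some fixed inequality $e$, not constant on $L$, is tight somewhere on $\BB(s)$. We then perform the following operations at time $s$, starting from the corner.

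{\it Contraction.} On $L$, the inequality $e$ depends on one or two clusters. We move these to the endpoints of their intervals at which $e$ is tight, shrink the intervals to those endpoints, and add $e$ to the equations of $L$. If $e$ depended on one cluster, this becomes constant and we have an admissible configuration. Otherwise the two clusters merge into a cluster $Z$, whose interval is a single point.

{\it Translation.} In the latter case we translate the box, with the current point, along $\xi_Z$ as far as it stays in $G_s$. Since $G_{t_0}$ has a vertex, $G_s$ contains no line, so we can choose a direction in which the motion stops. At the end, an inequality depending on $\xi_Z$ is tight somewhere on the box. If it is a moving bound, we orient $\xi_Z$ so that it is an upper bound and set $\beta_Z=h_Z(s)$, which gives an admissible configuration. If it is a fixed inequality, we apply a contraction to it, and $Z$ is one of the clusters involved.

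In each operation all clusters but at most two stay at their tight moving bounds, so the points visited form a $2$--chain in $G_s$. Each contraction lowers $\dim L$ by one, so there are at most $d$ of them altogether. This gives {\bf i)} and {\bf ii)}.

Under the additional assumptions we take all the $\xi_X$ with positive sign and always translate upward. The bottom of the box then never decreases.
\end{proof}

We derive that, in a monotone system, a motion of few clusters can be performed within faces of small dimension, if the other variables are allowed to increase.

\begin{Corollary}\label{follow} Let $P$ be a monotone $(d,m)$--system bounded above, and let $y\le y'$ be points of $P$. Let $A$ be a set of variables, containing all those where $y$ and $y'$ differ, which meets at most $a$ clusters of the smallest face containing $y$ and $y'$. Then there is an $(a+\dim y+2)$--chain of length $O(dm)$, lying above $y$, from $y$ to a point $y''\ge y'$ with $y''_A=y'_A$.
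\end{Corollary}

\begin{proof} We pass to coordinates on that face and discard the inequalities which become trivial. No remaining inequality is tight at both $y$ and $y'$. Let $K$ consist of the coordinates whose cluster meets $A$ and of those appearing in no inequality tight at $y$. Then $|K|\le a+\dim y$. Let $I$ be the set of the other coordinates. Each $v\in I$ appears in an inequality tight at $y$ and not at $y'$, which must have the form
\begin{equation}\label{follow1}
x_v\le\varphi(x_j),\qquad v\in I,\ j\in K.
\end{equation}

We set $x_K=b(t)=(1-t)y_K+ty'_K$ for $t\in[0,1]$. We take the inequalities involving only $I$ as fixed system, and all those of the form \eqref{follow1} as moving bounds. Then $y_I$ is a vertex of $G_0$. The omitted inequalities hold at $(b(t),y_I)$, and hence at $(b(t),\xi)$ whenever $\xi\ge y_I$. In particular $(b(t),\xi\vee y_I)\in P$ for $\xi\in G_t$, so $G_t$ is bounded above.

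We apply Proposition \ref{sweep}, including its last assertion. Each $h_X$ is a minimum of affine functions, so the curve $(b(t),c_n(t))$ consists of at most $m+1$ segments, each in a face of $P$ of dimension at most $|K|$. The $2$--chains give $(|K|+2)$--chains in $P$. The concatenation ends at $y''=(b(1),c_N(1))\ge y'$.
\end{proof}

\bigskip

\section{Segments with few moving clusters}\label{segments}

In this section $P$ is a monotone $(d,m)$--system, $p\le q$ are points of $P$, and $R$ is a nonempty set of variables. We set $z(t)=(1-t)p+tq$.

\begin{Definition} A {\it piece} consists of a nondegenerate closed interval $J\subset[0,1]$, an affine nondecreasing map $y:J\to P$ with
\[y\ge z,\qquad y_R=z_R\qquad\hbox{in $J$,}\]
and a partition of the nonconstant components of $y$ into {\it blocks}, each of them connected by inequalities \eqref{arc} which are tight at $y(t)$ for all $t\in J$.
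\end{Definition}

\begin{Proposition}\label{cover} The interval $[0,1]$ can be subdivided into the intervals of $O((m+d)\,d^{289})$ pieces, each having at most $4|R|$ blocks.
\end{Proposition}

The proof is at the end of the section. We need a measure of the complexity of a piece $(J,y)$. Let $V$ be its set of blocks.

An inequality $e$ of the form \eqref{arc} with $i\in A$ and $j\in B$, for distinct blocks $A$, $B$, is an {\it arc} from $A$ with {\it head} $B$. Extending $y$ affinely to $\R$, we set
\[f_e=y_i^{-1}\circ\varphi\circ y_j.\]
This function is affine and strictly increasing, and $f_e(t)\ge t$ in $J$. If $A$ is placed at $y_A(t')$ and $B$ at $y_B(t)$, then $e$ holds if and only if $t'\le f_e(t)$.

We fix once and for all a total order of the inequalities. The {\it key} of $e$ at time $t$ is the pair $(f_e(t),e)$, and keys are compared lexicographically. Given $S\subset V$, we denote by $\ell(A,S,t)$ the arc of least key at $t$ among those from $A$ with head in $S$, if there is any. Each arc equals $\ell(A,S,t)$ for an interval of times, possibly empty. Let $n(A,S)$ be the number of distinct arcs $\ell(A,S,t)$, $t\in J$.

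A {\it $\theta$--sample} of a set contains each element independently with probability $\theta$. We define, with $S$ a $\theta$--sample of $V$,
\[M(\theta)=\EE\sum_{A\in V}n(A,S),\qquad\qquad \Psi=\sum_{l\ge0}2^{-l}M(2^{-l}).\]
Clearly $M(1)\le\Psi\le2m$.

\begin{Lemma}\label{step} Consider a piece with $k>4|R|$ blocks. Its interval can be subdivided into $N\le1+2\Psi/k$ intervals $J'$, carrying pieces with $k_{J'}$ blocks and complexity $\Psi_{J'}$, such that
\[k_{J'}\le\frac{31}{32}\,k,\qquad\qquad\sum_{J'}(\Psi_{J'}+k_{J'})\le2^{13}(\Psi+k).\]
\end{Lemma}

\begin{proof} We set $\omega=\max J$ and
\[g_A(t)=\min\big(\{\omega\}\cup\{f_e(t)\mid e\ \hbox{arc from $A$}\}\big).\]
This function is nondecreasing and $t\le g_A(t)\le\omega$ in $J$. If each block $A$ is placed at $y_A(\tau_A)$, with $\tau_A\in\{t,g_A(t)\}$, we get a point of $P$. In fact $\tau_A\le f_e(t)\le f_e(\tau_B)$ for any arc $e$ from $A$ to $B$, while any other inequality involves at most one block and holds because $y(J)\subset P$.

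\smallskip
{\it Subdivision.} For each $A$ we mark the times where $\ell(A,V,t)$ changes and the time where $\min_e f_e$ reaches $\omega$. There are at most $M(1)\le\Psi$ marks, counted with multiplicity. We subdivide $J$ greedily into $N\le1+2\Psi/k$ intervals $J'$ with at most $k/2$ interior marks each.

We fix $J'$. A block $A$ is {\it steady} if it does not meet $R$ and has no mark in the interior of $J'$. At least $k/4$ blocks are steady. For such a block, either $g_A=\omega$ in $J'$, or $g_A=f_e$ in $J'$ for a single arc $e$, whose head we denote by $\pi(A)$.

\smallskip
{\it Contraction.} Let $T$ be a $\frac12$--sample of $V$. We say that a steady block $A$ is {\it advanced} if $A\notin T$ and either $g_A=\omega$ in $J'$ or $\pi(A)\in T$. We set $\tau_A=g_A$ for advanced blocks and $\tau_A=\mathrm{id}$ for the others, and we replace $y_A$ by $y_A\circ\tau_A$ in $J'$. An advanced block either becomes constant, or is joined to $\pi(A)$ by an arc tight in the whole of $J'$, and we then merge it with $\pi(A)$. This defines a piece on $J'$. Each new block contains exactly one old block which is not advanced, its {\it center}. All blocks of $T$ are centers.

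The expected number of advanced blocks is at least $k/16$, and their number is at most $k$. Therefore
\begin{equation}\label{step1}
\PP\big(k_{J'}\le\tfrac{31}{32}k\big)\ge\tfrac1{31}.
\end{equation}

\smallskip
{\it Estimate of the complexity.} We claim that
\begin{equation}\label{step2}
\sum_{J'}\EE\,M_{J'}(\theta)\le32\,M(\theta/2)+16\,Nk\qquad\hbox{for $0<\theta\le1$.}
\end{equation}
Let $U$ be a $\theta$--sample of $V$ independent of $T$. The new blocks with center in $U$ form a $\theta$--sample, which we use to compute $M_{J'}(\theta)$. The set $S=T\cap U$ is a $\frac\theta2$--sample of $V$.

Given $J'$, an old arc $e$ from $A$ to $B$, and $\tau\in\{\mathrm{id},g_B\}$, let $E(J',e,\tau)$ be the event that there is $t\in J'$ such that
\begin{itemize}
\item[{\bf a)}] $e$ has the least key at time $\tau(t)$ among the arcs from $A$ to $B$;
\item[{\bf b)}] this key is less than the key at time $t$ of every arc from $A$ with head in $S\setminus\{B,\pi(A),\pi(B)\}$.
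\end{itemize}
Here keys refer to the old piece, and undefined values of $\pi$ are omitted.

Every new arc is an old arc. For an old arc $e$ from $A$ to $B$, the new function is $\tau_A^{-1}\circ f_e\circ\tau_B$, with $\tau_A$ extended affinely from $J'$. Hence the new arcs leaving the same old block $A$ are ordered at time $t$ by the pairs $(f_e(\tau_B(t)),e)$. The arcs in {\bf b)} point to centers belonging to $U$, other than the center of the new block containing $A$. Consequently, if $e$ is counted in the new piece, then $E(J',e,\tau_B)$ occurs and the center of the new block containing $B$ belongs to $U$. This center is $B$ if $B$ is not advanced and $\pi(B)$ otherwise, and the events $E$ do not depend on the random choices at these two blocks. Thus
\[\EE\,M_{J'}(\theta)\le\theta\sum_{e,\tau}\PP\big(E(J',e,\tau)\big).\]

Let $E^*(J',e,\tau)$ be the event that $E(J',e,\tau)$ occurs and
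\[S\cap\{B,\pi(A),\pi(B)\}=\{B\}.\]
By independence $\PP(E^*)\ge\frac\theta8\,\PP(E)$. When $E^*$ occurs, since keys increase in time and $\tau(t)\ge t$, there is $t\in J'$ such that
\begin{equation}\label{step3}
e=\ell(A,S,\tau(t))\qquad\hbox{and}\qquad\ell(A,S,t)\ \hbox{has head $B$.}
\end{equation}

We fix $S$, $A$ and count the solutions of \eqref{step3}. Let $n_B$ be the number of arcs $\ell(A,S,t)$, $t\in J$, with head $B$, and let $N_B$ be the number of intervals $J'$ in which $\ell(A,S,t)$ has head $B$ at some time. We order both the intervals and these arcs by time. Since $\tau$ is nondecreasing, the pairs $(J',e)$ satisfying \eqref{step3} for given $B$, $\tau$ are totally ordered in the product order, so there are at most $N_B+n_B$ of them. For the same reason there are at most $N+n(A,S)$ pairs $(J',\ell(A,S,t))$ with $t\in J'$, whence $\sum_BN_B\le N+n(A,S)$. Also $\sum_Bn_B=n(A,S)$.

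Summing over $B$ and the two choices of $\tau$, at most $4n(A,S)+2N$ of the events $E^*$ with $e$ leaving $A$ occur. Summing over $A$ and taking expectations, we get \eqref{step2}.

\smallskip
{\it Conclusion.} From \eqref{step2} and $Nk\le k+2\Psi$ we derive
\[\sum_{J'}\EE\,\Psi_{J'}\le64\,\Psi+32\,Nk\le128\,\Psi+32\,k.\]
By \eqref{step1} and Markov's inequality we can choose $T$, separately for each $J'$, with $k_{J'}\le\frac{31}{32}k$ and $\Psi_{J'}\le32\,\EE\,\Psi_{J'}$. The sum in the statement is then at most $32(128\Psi+32k)+k+2\Psi\le2^{13}(\Psi+k)$.
\end{proof}

\begin{proof} ({\bf of Proposition \ref{cover}}) We start from $([0,1],z)$, with single variables as blocks, and apply Lemma \ref{step} to every piece having more than $4|R|$ blocks. A piece of generation $j$ has at most $d\exp(-j/32)$ blocks, so it is subdivided only if $j\le32\ln d$. The sum of $\Psi+k$ over generation $j$ is at most $2^{13j}(2m+d)$, and generation $j+1$ has at most twice as many pieces as this sum. Since $13\cdot32\cdot\ln2<289$, the assertion follows.
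\end{proof}

\bigskip

\section{Analysis of monotone systems}\label{monotone}

We denote by $\Delta(d,m)$ the least number such that, in any monotone $(d,m)$--system bounded above, any vertex $p$ is joined to the top by a path of at most $\Delta(d,m)$ edges contained in $\{x\ge p\}$. It is finite by Lemma \ref{elementary} {\bf iii)}, as there are at most $2^m$ vertices.

\begin{Theorem}\label{mono} We have $\Delta(d,m)=O(m\,d^{900})$.
\end{Theorem}

The proof occupies the remainder of the section. Throughout, $P$ is a monotone $(d,m)$--system with top $q$, and $p$ is a vertex. We first dispose of the dependence on $m$.

\begin{Lemma}\label{few} We have $\Delta(d,m)\le(m+1)\,\Delta(d,d^2+d)$.
\end{Lemma}

\begin{proof} For each ordered pair $(i,j)$ we select, among the inequalities \eqref{arc} with least $\varphi(p_j)$, one of least slope. We add at most $d$ inequalities of $P$ determining the vertex $p$, and the bounds $x\le q$. This defines a monotone $(d,d^2+d)$--system $P'\supset P$, with vertex $p$ and top $q$. We follow a path of at most $\Delta(d,d^2+d)$ edges of $P'$ from $p$ to $q$, lying above $p$, as long as it stays in $P$. Faces of $P'$ intersect $P$ in faces of $P$, so we obtain an edge path of $P$. It ends at $q$, or at a vertex $p'\ge p$ where the original path leaves $P$.

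In the second case some inequality of $P$ is tight at $p'$ and violated at a point $x\in P'$ with $p\le x\le q$. It cannot be a bound on one variable, so it reads $x_i\le\tilde\varphi(x_j)$. If $\varphi$ is the function selected for $(i,j)$, then
\[\tilde\varphi(p_j)\ge\varphi(p_j),\qquad\tilde\varphi(x_j)<x_i\le\varphi(x_j),\]
so $\tilde\varphi$ has smaller slope than $\varphi$.

We start again from $p'$. Since a minimum of affine functions is concave, no selected slope increases. The one for $(i,j)$ strictly decreases, because $\tilde\varphi$ is tight at $p'$. This can happen at most $m$ times.
\end{proof}

From now on $m\le d^2+d$ and $d$ is large. We set $z(t)=(1-t)p+tq$ and $r=\lceil\sqrt d\,\ln d\rceil$. Given a set $R$ of variables and $t\in[0,1]$, we define
\[Q_t=\{x\in P\mid x\ge z(t),\ x_R=z_R(t)\},\]
and denote by $\bar x(t)$ the top of $Q_t$.

\begin{Lemma}\label{roots} There is a nonempty $R$ with $|R|=O(r)$ enjoying the following property. For any $t$ and any variable $v$, some $w\in Q_t$ with $w_v=\bar x_v(t)$ differs from $z(t)$ in at most $r$ components.
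\end{Lemma}

The proof is in Appendix \ref{approots}. We fix such a set $R$ and put $\kappa=10|R|+r+2$.

\begin{Lemma}\label{mix} Any $y\in Q_t$ with $\dim y\le\kappa$ in $P$ is joined to $\bar x(t)$ by a $\kappa$--chain in $P$ of length $O(d^4)$, whose points belong to $Q_t$.
\end{Lemma}

\begin{proof} We work in the monotone system $P'=P\cap\{x_R=z_R(t)\}$. We first move from $y$ to the top of the smallest face of $P'$ containing it. This step stays in a face of $P$ of dimension at most $\kappa$, so we can assume that $y$ is a vertex of $P'$.

Suppose $y_v<\bar x_v(t)$ and take $w$ as in Lemma \ref{roots}. Since $y\ge z(t)$, the point $y\vee w$ differs from $y$ in at most $r$ components. Corollary \ref{follow} gives an $(r+2)$--chain in $P'$ of length $O(d^3)$, lying above $y$, which ends above $y\vee w$. With one more step, to the top of the smallest face containing the endpoint, we are at a vertex of $P'$ again. By Lemma \ref{elementary} {\bf iv)} this is a $\kappa$--chain in $P$.

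The new vertex belongs to $Q_t$ and agrees with $\bar x(t)$ in more components than $y$. We reach $\bar x(t)$ after at most $d$ repetitions.
\end{proof}

\begin{Proposition}\label{phase} There is a $\kappa$--chain in $P$ of length $O(d^{295})$ from $p$ to $q$, lying above $p$.
\end{Proposition}

\begin{proof} Let $([t,t'],y)$ be one of the $O(d^{291})$ pieces given by Proposition \ref{cover}. Let $F$ be the smallest face containing $y(t)$ and $y(t')$, and let $A$ be the union of $R$ and the blocks. Then $A$ meets at most $5|R|$ clusters of $F$. We denote by $Y$ the top of $\{x\in F\mid x_A=y_A(t)\}$, so that $Y\in Q_t$ and $\dim Y\le5|R|$.

The point $Y'=Y\vee y(t')\in F$ agrees with $y(t')$ on $A$ and with $Y$ elsewhere. Corollary \ref{follow}, applied to $Y\le Y'$, yields a $\kappa$--chain of length $O(d^3)$, lying above $Y$, from $Y$ to some $Y''\in Q_{t'}$. Applying Lemma \ref{mix} to $Y$ and $Y''$, we join $\bar x(t)$ to $\bar x(t')$ in $O(d^4)$ steps.

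We concatenate these chains. Finally $p$ is joined to $\bar x(0)$ by Lemma \ref{mix}, and $\bar x(1)=q$.
\end{proof}

\begin{proof} ({\bf of Theorem \ref{mono}}) We replace each point of the above chain by the top of the smallest face containing it. We get a sequence of vertices above $p$, going from $p$ to $q$, in which any two consecutive ones lie in a face of dimension at most $\kappa$. By Lemma \ref{elementary} {\bf i)}, each of the two is joined to the top of that face by at most $\Delta(\kappa,d^2+d)$ edges lying above it, and hence above $p$.

We set $D(d)=\Delta(d,d^2+d)$. For $d$ large we have $\kappa\le d^{2/3}$, and Lemma \ref{few} gives
\[D(d)\le O(d^{295})\,\Delta(\kappa,d^2+d)\le d^{300}\,D(\lfloor d^{2/3}\rfloor).\]
By induction $D(d)=O(d^{900})$. Another application of Lemma \ref{few} ends the proof.
\end{proof}

\bigskip

\section{General systems and diameter estimate}\label{general}

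We now drop monotonicity and boundedness. The main step is to bring one variable to a prescribed value.

\begin{Proposition}\label{transport} Let $P$ be a $(d,m)$--system, $p$ a vertex and $x^*$ a point of $P$. There is a $3$--chain in $P$ of length $O(m^2d^{902})$ from $p$ to a vertex of $P\cap\{x_1=x^*_1\}$.
\end{Proposition}

\begin{proof} We are free to change the sign of any variable. In particular we can assume $t^*:=x^*_1\ge p_1$.

Given a set $K$ of variables containing $1$, we denote by $I$ its complement. Let $P_K\subset\R^K$ be defined by the inequalities of $P$ which involve only $K$ and are either bounds on one variable or of the form \eqref{arc}. An inequality with one variable in $K$ and one in $I$ is {\it receding} or {\it approaching}, according to whether the coefficient of the variable in $K$ is negative or positive.

We call {\it state} a pair $(x,K)$ with $x\in P$, $t_0:=x_1\le t^*$, such that
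\begin{itemize}
\item[{\bf a)}] $x_K$ is the bottom of $\{y\in P_K\mid y_1\ge t_0\}$;
\item[{\bf b)}] $x_I$ is a vertex of the fiber $\{\xi\mid(x_K,\xi)\in P\}$.
\end{itemize}
The pair $(p,\{1\})$ is a state.

\smallskip
{\it Enlarging $K$.} Suppose that an approaching inequality is tight at a state. Changing, if necessary, the sign of its variable $v\in I$, we write it as $x_i\le\varphi(x_v)$ with $i\in K$. Any $y\in P_{K\cup\{v\}}$ with $y_1\ge t_0$ satisfies $y_K\ge x_K$, and so $y_v\ge x_v$. Thus {\bf a)} holds for $K\cup\{v\}$. Condition {\bf b)} persists too, since a vertex remains a vertex in any section through it. Hence $(x,K\cup\{v\})$ is a state.

This can occur at most $d$ times. It is then enough to start from a state where all approaching inequalities are strict, and to find a $3$--chain of length $O(m^2d^{901})$ leading either to the desired vertex or to a state where one of them is tight.

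\smallskip
{\it The forced motion.} For $t\in[t_0,t^*]$, let $b(t)$ be the bottom of $\{y\in P_K\mid y_1\ge t\}$. We have $x_K\le b(t)\le x^*_K$, and $b_1(t)=t$ by convexity. The components of $b$ are nondecreasing, and they are continuous, being values of linear programs with $t$ in the right--hand side.

An inequality involving only $K$, and not used in $P_K$, has two coefficients of equal sign. It holds at both $x_K$ and $x^*_K$, and therefore
\begin{equation}\label{transport1}
\hbox{it holds at any $y$ with $x_K\le y\le x^*_K$.}
\end{equation}

We apply Proposition \ref{sweep} in $[t_0,t^*]$. The fixed system consists of the inequalities involving only $I$, and the moving bounds are the receding inequalities with the variables of $K$ set to $b(t)$. Since no approaching inequality is tight, $x_I$ is a vertex of $G_{t_0}$.

We treat the configurations in turn. Assume that we have reached $(b(s_{n-1}),c_n(s_{n-1}))$, and that all approaching inequalities are strict there. Let $s$ be the first time in $[s_{n-1},s_n]$ at which some approaching inequality is not strict on the whole of $\{b(s)\}\times\BB_n(s)$. If there is no such time, we set $s=s_n$.

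\smallskip
{\it From $s_{n-1}$ to $s$.} We assume $s>s_{n-1}$, otherwise there is nothing to do. By continuity, the approaching inequalities hold weakly on $\{b(s)\}\times\BB_n(s)$. The curve $b$ may have too many breakpoints, so we replace it. The monotone system
\[W=\{y\in P_K\mid s_{n-1}\le y_1\le s\}\]
has bottom $b(s_{n-1})$, and $b(s)$ is a vertex of $W$, being the bottom of a face. By Theorem \ref{mono}, applied to $-W$, these two points are joined by a path of $O(m\,d^{900})$ edges of $W$ whose points $y$ satisfy
\begin{equation}\label{transport2}
b(s_{n-1})\le y\le b(s).
\end{equation}

For such $y$ and any cluster $X$ of the configuration, let $h_X[y]$ be the least upper bound on $\xi_X$ given by the receding inequalities when the variables of $K$ are set to $y$. Let $c[y]$ be the point of the flat with coordinates $h_X[y]$. By \eqref{transport2},
\[\beta_X\le h_X(s_{n-1})\le h_X[y]\le h_X(s),\]
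so that $c[y]\in\BB_n(s)$. We check that $(y,c[y])\in P$.
\begin{itemize}
\item[--] The inequalities involving only $I$ hold on $\BB_n(s)$.
\item[--] Those involving only $K$ hold by $y\in P_K$ and \eqref{transport1}.
\item[--] The approaching ones hold at $(b(s),c[y])$, and $y\le b(s)$.
\item[--] The receding ones bounding some $\xi_X$ from above hold by the definition of $h_X[y]$. The other receding ones hold at $(b(s_{n-1}),c_n(s_{n-1}))$, and they persist when $y$ and the $\xi_X$ increase.
\end{itemize}

An edge of $W$ lies in a face of $P_K$ of dimension at most $2$. It splits into at most $m+1$ segments on which each $h_X[y]$ is attained by a single inequality. These inequalities and the equations of the flat determine the variables of $I$ from those of $K$. Hence $y\mapsto(y,c[y])$ maps each segment into a face of $P$ of dimension at most $2$. We have reached $(b(s),c_n(s))$ by a $2$--chain of length $O(m^2d^{900})$.

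\smallskip
{\it At time $s$.} The point $b(s)$ lies in a face of $P_K$ of dimension at most $1$. Hence a $2$--chain in $G_s$ respecting the approaching inequalities gives a $3$--chain in $P$.

Suppose first that some approaching inequality is not strict on the whole of $\{b(s)\}\times\BB_n(s)$. As it involves one variable of $I$, it fails to be strict at a point of the box differing from the corner in at most one cluster. We move from the corner toward this point until some approaching inequality is tight.

Otherwise $s=s_n$. If $n=N$, then $(b(t^*),c_N(t^*))$ is a vertex of $P\cap\{x_1=t^*\}$ and we are done. If $n<N$, we follow the segments of the $2$--chain from $c_n(s)$ to $c_{n+1}(s)$, and stop as soon as an approaching inequality is tight. If this does not happen, we pass to the next configuration.

Whenever we stop at a tight approaching inequality, we are in a face of dimension at most $2$ of the fiber over $b(s)$. One more step, to a vertex of the smallest face of the fiber containing the current point, keeps the inequality tight and gives a state.

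There are at most $d+1$ configurations, so the total length is $O(m^2d^{901})$, as required.
\end{proof}

We can now state and prove the main result.

\begin{Theorem}\label{main} Let $P\subset\R^d$ be a pointed polyhedron defined by $m$ linear inequalities, each with at most two nonzero coefficients. Any two vertices of $P$ are joined by a path of $O(m^3d^{903})$ edges.
\end{Theorem}

\begin{proof} Let $u\ne v$ be vertices, and let $F$ be the smallest face containing both. We regard $F$ as a full--dimensional $(d,m)$--system by Lemma \ref{elementary} {\bf i)}. We choose a nontrivial inequality of $F$ tight at $v$, and denote by $x_i$, $x_j$ its variables, possibly equal.

By Proposition \ref{transport} we go from $u$ to a vertex of $F\cap\{x_i=v_i\}$. Applying it again within this section, we reach a point where $x_j=v_j$ as well, so that the chosen inequality is tight. By Lemma \ref{elementary} {\bf iv)} we have a $4$--chain in $F$ of length $O(m^2d^{902})$.

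We replace each of its points by a vertex of the smallest face containing it. By Theorem \ref{larman}, consecutive vertices are at distance at most $8m$. Thus $u$ is joined by $O(m^3d^{902})$ edges to a vertex which lies, together with $v$, in a proper face of $F$. After at most $d$ repetitions we arrive at $v$.
\end{proof}

\begin{Remark} We have made no attempt to optimize the exponent of $d$, which comes mostly from the constants in Lemma \ref{step}. The paths we construct need not improve a given linear objective at each step, so Theorem \ref{main} does not by itself provide a polynomial pivot rule for the simplex method.
\end{Remark}

\bigskip

\begin{appendix}

\section{Basic material on flats and faces}\label{basic}

We recall that the smallest face containing some given points has dimension equal to the number of variables minus the rank of the inequalities tight at all of them.

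\begin{proof} ({\bf of Lemma \ref{elementary}}) We join two variables when they appear in the same equation of $L$. In a connected component, every variable is an invertible affine function of any other, increasing in the monotone case. The solutions on a component therefore form a point or a line, and $L$ is the product of these sets. The clusters are the components giving lines. Substituting the coordinates in the inequalities, we get {\bf i)}.

If $x$, $y$ satisfy \eqref{arc}, so do their maximum and minimum, since $\varphi$ is increasing. The same is clear for bounds on one variable. If $P$ is bounded above, we take a maximizer of each variable, and the componentwise maximum of these points is the top. It is a vertex, as the only maximizer of $\sum_ix_i$. The argument for the bottom is symmetric. This shows {\bf ii)}.

By {\bf i)}, the direction of any edge of a monotone system is either nonnegative or nonpositive. The nonzero vector $q-p\ge0$, with $q$ the top, belongs to the cone generated by the edge directions at $p$. One of them is thus nonnegative, and the corresponding edge is bounded. This gives {\bf iii)}.

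Finally, each hyperplane or slab adds at most one to the rank of the tight constraints, which implies {\bf iv)}.
\end{proof}

\section{Choice of the set $R$}\label{approots}

\begin{proof} ({\bf of Lemma \ref{roots}}) We view \eqref{arc} as a directed edge from $i$ to $j$. Composing the functions along a walk from $v$ to $u$, we get an inequality of the same form, valid on $P$. Let $\psi^l_{vu}$ be the minimum of these compositions over the walks with at most $2^l$ edges. The empty walk gives the identity, and the minimum is $+\infty$ if there is no walk. We have
\[\psi^{l+1}_{vu}=\min_a\ \psi^l_{va}\circ\psi^l_{au}.\]
When finite, these functions are concave, increasing and piecewise affine. For such functions the number of affine parts is subadditive under both composition and minimum. Hence $\psi_{vu}:=\psi^l_{vu}$, with $l=\lceil\log_2d\rceil$, has at most $(m+1)(2d)^l$ parts.

Given $v$ and $t$, we list the variables $u$ by increasing value of $\psi_{vu}(z_u(t))$, breaking ties by index. By the above bound, and since $m\le d^2+d$, only $\exp(O(\ln^2d))$ lists occur as $v$ and $t$ vary. A $\theta$--sample with $\theta=C\ln d/\sqrt d$ misses the first $r$ entries of a given list with probability at most $\exp(-C\ln^2d)$. Taking for $C$ a large constant, we find a set $R$ of size $O(r)$ which meets the first $r$ entries of every list.

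We fix $v$, $t$ and omit $t$ from the notation. Let $w$ be the bottom of $\{x\in P\mid x\ge z,\ x_v\ge\bar x_v\}$. Since $z\le w\le\bar x$, we have $w\in Q_t$ and $w_v=\bar x_v$.

We claim that every $u$ with $w_u>z_u$ can be reached from $v$ along edges tight at $w$. Otherwise, let $Z$ be the set of such variables which cannot be reached. We replace $w_u$ by $w_u-\varepsilon(w_u-z_u)$ for $u\in Z$, with $\varepsilon>0$ small. Bounds on one variable persist, and an inequality \eqref{arc} can only be endangered if it is tight at $w$ and $j\in Z$. In this case $i$ cannot be reached either, so $i\in Z$ or $w_i=z_i$, and the inequality persists by convexity. As $v\notin Z$, this contradicts the minimality of $w$.

Let then $w_u>z_u$. The composition along a simple tight path from $v$ to $u$ is strictly increasing and maps $w_u$ to $w_v$. Since $\bar x_R=z_R$, we deduce
\[\psi_{vu}(z_u)<w_v=\bar x_v\le\psi_{v\rho}(z_\rho)\qquad\hbox{for any $\rho\in R$.}\]
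So $u$ precedes all the elements of $R$ in the list, and there are fewer than $r$ such variables.
\end{proof}

\end{appendix}

\end{document}
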